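# Homogenization of elliptic problems: two-term spectral asymptotics at the scale of the period

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A_{D,\varepsilon}$ and $\mathcal A_{N,\varepsilon}$ be the Dirichlet and Neumann realizations of a strongly elliptic system $b(\mathbf D)^*g(x/\varepsilon)b(\mathbf D)$ in a bounded domain $\mathcal O\subset\mathbb R^d$. The periodic matrix $g$ is only bounded and positive definite. We count the eigenvalues below $E\varepsilon^{-2}$, where the wavelength is comparable to the period. Their number is
$$\varepsilon^{-d}|\mathcal O|\mathcal N(E)+\varepsilon^{1-d}\Sigma(E)+o(\varepsilon^{1-d})$$
for almost every $E$ at which the closed trajectories of a certain billiard with diffraction have measure zero. Here $\mathcal N$ is the integrated density of states, and $\Sigma$ is determined by half-space problems. The condition on trajectories is verified for generic smooth domains and, for scalar equations and small $E$, for polyhedra.

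## Introduction

**0.1. The class of operators.** Let $d\ge2$. Let $b(\mathbf D)=\sum_l b_lD_l$ be an $(m\times n)$-matrix operator with constant coefficients such that $\operatorname{rank}b(\xi)=n$ for $0\ne\xi\in\mathbb R^d$. Let $g$ be a measurable Hermitian $(m\times m)$-matrix function which is bounded, uniformly positive definite and $\mathbb Z^d$-periodic. Other lattices reduce to $\mathbb Z^d$ by a linear change of variables. We study the operators $\mathcal A_{\dagger,\varepsilon}$, $\dagger=D,N$, given in a bounded domain $\mathcal O$ by $b(\mathbf D)^*g(x/\varepsilon)b(\mathbf D)$ with the Dirichlet or Neumann condition.

**0.2. A survey of known results.** For $\partial\mathcal O\in C^{1,1}$, Suslina [Su] compared $\mathcal A_{\dagger,\varepsilon}$ with the effective operator $\mathcal A^0_\dagger$:
$$\|(\mathcal A_{\dagger,\varepsilon}-\zeta)^{-1}-(\mathcal A^0_\dagger-\zeta)^{-1}\|\le C(\arg\zeta)\,(|\zeta|^{-1/2}\varepsilon+\varepsilon^2),\qquad \zeta\notin\mathbb R_+,\ |\zeta|\ge1 .$$
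The error is smaller than the resolvent as long as $|\zeta|\ll\varepsilon^{-2}$. The eigenvalue estimate $|\lambda_{j,\varepsilon}-\lambda_{j,0}|\le C\varepsilon\lambda_{j,0}^{3/2}$ of Kenig, Lin and Shen [KLS] has the same range. Finer information is available for eigenvalues of fixed index [Zh] and for spectral clusters up to $\varepsilon^{-4/3}$ [HZ].

At $\lambda=E\varepsilon^{-2}$ the effective operator must be replaced by the Bloch bands. Allaire and Conca [AC] showed that the limit spectrum at this scale consists of the bands and a boundary layer spectrum. Gontier [Go] showed that, for half-planes of irrational slope, edge states fill the gaps. The counting function has the classical leading term $\varepsilon^{-d}|\mathcal O|\mathcal N(E)$; see Shubin [Sh]. For a planar interface, a surface density of states was defined as a distribution in [EKSS].

For the Laplacian, the second term of the counting function is the subject of Weyl's conjecture. Ivrii [I] proved it for smooth domains whose periodic billiard trajectories have measure zero. Systems and branching billiards are treated in [SV], and generic domains in [PS]. Frank and Larson [FL] obtained the second term for Riesz means in Lipschitz domains.

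These results do not apply when the coefficients oscillate at the wavelength. The model problem at the boundary is then quasiperiodic, and one incident wave produces infinitely many reflected waves. We know of no earlier two-term formula for the counting function in this regime in general domains.

**0.3. Main results.** We prove the analog of Ivrii's theorem for periodic media:
$$N_\varepsilon(E\varepsilon^{-2})=\varepsilon^{-d}|\mathcal O|\,\mathcal N(E)+\varepsilon^{1-d}\,\Sigma(E)+o(\varepsilon^{1-d}),\qquad\varepsilon\to0. \tag{0.1}$$
It holds for almost every $E$ satisfying a nonperiodicity condition (Theorem 1.4). Systems, both boundary conditions, and all spectral bands are covered, with no smoothness of $g$. For any given $b$ and $g$, formula (0.1) holds for almost every $E>0$ in a generic smooth domain (Theorem 1.5).

**0.4. The method.** A Birman–Schwinger reduction turns the problem into counting the positive eigenvalues of a matrix which is of Toeplitz type away from the boundary. The use of local averages in this reduction is related to [MP]. We add absorption near the boundary and study the argument of the determinant. A positive commutator estimate of Morawetz–Mourre type bounds the Green matrix up to the real axis.

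For spectral parameters at a fixed distance $\tau$ from the real axis, the determinant has local two-term asymptotics. We descend to the real axis in three steps.

1. To reach a distance $K\varepsilon$, we compare the matrix with models in which waves move in one direction only. The comparison errors are boundary traces. They are small because incoming and outgoing waves are asymptotically orthogonal.
2. To pass from large $K$ to arbitrary $K>0$, we use nonperiodicity, as in [DG, I]. The tool is Wigner measures [GMMP, GL]. An inequality for fluxes replaces the unknown reflection coefficients.
3. We remove the absorption by an inequality of Pleijel type [Pl] and by averaging in $E$.

**0.5. Scope of the results.** We do not prove (0.1) for every $E$. Nor do we verify nonperiodicity for every smooth domain; for the Laplacian this would include Ivrii's conjecture on periodic billiards. Boundary pieces of positive measure with rational normal are excluded.

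**0.6. Plan of the paper.** Chapter 1 (§1, 2) contains the statements and the reduction to a lattice. Chapter 2 (§3–6) contains the proof of (0.1). In Chapter 3 (§7) nonperiodicity is verified.

**0.7. Notation.** We put $Y=[0,1)^d$, $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ and $\langle x\rangle=1+|x|$. The measure $dk$ on $\mathbb T^d$ has mass one, and $\mathcal H^{d-1}$ is the Hausdorff measure. For an operator $L$ we write $\operatorname{Im}L=(L-L^*)/2i$. The numbers of positive, negative and zero eigenvalues are $n_+,n_-,n_0$. For Hilbert–Schmidt operators, $\|\cdot\|_2$ is the norm and $(\cdot,\cdot)$ is the inner product.

A symbol $a(k)=\sum_q\hat a(q)e^{-iq\cd\,k}$ defines the operator $a(\mathbf D)$ on $\mathbb Z^d$ with matrix $\hat a(x-y)$. The derivative of $a$ in a direction $\mathbf e$ is $\partial_{\mathbf e}a$.

# Chapter 1. The problem and its reduction to a lattice

## §1. The results

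**1.1. The operators and the domain.** For an open set $Q$, let $\mathcal A_Q$ be generated by the form
$$\mathfrak a_Q[u]=\int_Q\langle g\,b(\mathbf D)u,b(\mathbf D)u\rangle\,dx$$
on $H^1_0(Q;\mathbb C^n)$ or on $H^1(Q;\mathbb C^n)$. One of these two cases is fixed throughout.

In the Neumann case we assume, as in [Su], that $\operatorname{rank}b(\xi)=n$ for $0\neq\xi\in\mathbb C^d$. Then $\|\mathbf Du\|^2\le C(\mathfrak a_Q[u]+\|u\|^2)$ in every bounded Lipschitz domain [Ne, §3.7].

**Condition 1.1.** *The set $\mathcal O$ is open and bounded, with Lipschitz boundary. The boundary is of class $C^1$ outside a closed set $Z$ of zero surface measure. The outer normal satisfies $\nu(X)\notin\mathbb R\mathbb Z^d$ for almost every $X\in\partial\mathcal O$.*

Put $\Omega=\varepsilon^{-1}\mathcal O$. Let $N_\varepsilon(\lambda)$ be the number of eigenvalues of $\mathcal A_{\dagger,\varepsilon}$ below $\lambda$. Then $N_\varepsilon(E\varepsilon^{-2})$ is the number of eigenvalues of $\mathcal A_\Omega$ below $E$.

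**1.2. The two coefficients.** Let $E_1(k)\le E_2(k)\le\dots$ be the band functions of $\mathcal A_{\mathbb R^d}$. Put
$$\mathcal N(E)=\int\#\{l:E_l(k)<E\}\,dk,\qquad \mathcal R_\varepsilon(E)=\varepsilon^{d-1}\big(N_\varepsilon(E\varepsilon^{-2})-\varepsilon^{-d}|\mathcal O|\mathcal N(E)\big).$$
Let $H(\nu,t)=\{y:y\cdot\nu<t\}$. For $f\in C_0^\infty[0,\infty)$, the *surface density of states* in the direction $\nu$ is
$$\mathfrak s_\nu(f)=\int_{\mathbb R}\Big(\operatorname{tr}\big(1_Yf(\mathcal A_{H(\nu,t)})1_Y\big)-|Y\cap H(\nu,t)|\int f\,d\mathcal N\Big)\,dt .$$
The first theorem defines the second coefficient.

**Theorem 1.2.** *Under Condition 1.1 there is a locally finite set $\mathcal T\subset[0,\infty)$ with the following property. On compact subsets of $(0,\infty)\setminus\mathcal T$, the functions $\mathcal R_\varepsilon$ are uniformly bounded for small $\varepsilon$ and converge weak-$*$ to a function $\Sigma$. For $\varphi\in C_0^\infty((0,\infty)\setminus\mathcal T)$ and $f(E)=\int_E^\infty\varphi$ we have*
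$$\int\varphi\,\Sigma\,dE=\int_{\partial\mathcal O}\mathfrak s_{\nu(X)}(f)\,dS(X).\tag{1.1}$$

**1.3. The billiard with diffraction.** Let $F_E=\{k:E_l(k)=E\text{ for some }l\}$ be the Fermi surface. Let $F_E^\circ$ consist of those $k\in F_E$ near which the corresponding $E_l$ has constant multiplicity and at which $v(k):=\nabla E_l(k)\neq0$. On $F_E^\circ$ we put $\mathbf n=v/|v|$.

The band functions are Lipschitz. Outside a closed null set they are analytic and have locally constant multiplicity (cf. [W]). By the coarea formula, for almost every $E$,
$$\mathcal H^{d-1}(F_E)<\infty,\qquad\mathcal H^{d-1}(F_E\setminus F_E^\circ)=0.\tag{1.2}$$

A *chord* $\mathfrak c$ consists of a momentum $k\in F_E^\circ$ and an open segment in $\mathcal O$ with direction $\mathbf n(k)$. Both ends of the segment must lie in $\partial\mathcal O\setminus Z$, and the segment must be transversal to the boundary there. Chords carry the measure
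$$d\mathfrak c=|\mathbf n\cdot\nu|\,dS\,d\mathcal H^{d-1}(k),$$
which may be computed at either end. By the area formula, almost every point of $\mathcal O\times F_E^\circ$ lies on a chord, and $dX\,d\mathcal H^{d-1}=ds\,d\mathfrak c$, where $s$ is the arc length.

A chord with momentum $k'$ *follows* a chord with momentum $k$ if it starts at the point $X$ where the latter ends, and
$$k'=k+s\nu(X)\pmod{2\pi\mathbb Z^d}\quad\text{for some }s\in\mathbb R.\tag{1.3}$$
A chord is *periodic* if it belongs to a finite cycle of chords, each following the preceding one.

**Condition 1.3 (nonperiodicity at $E$).** *The periodic chords have measure zero.*

In a spectral gap there are no chords, and the condition is void. Our main result is the following.

**Theorem 1.4.** *Let Condition 1.1 hold. For almost every $E>0$ at which Condition 1.3 holds, formula* (0.1) *is valid, with $\Sigma$ given by* (1.1).

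Fix an open ball $B_0$ and $1\le l\le\infty$. Let $\mathfrak X$ be the open subset of $C^l(\overline{B_0};\mathbb R)$ formed by the functions $\phi$ which are positive on $\partial B_0$ and have $0$ as a regular value. Put $\mathcal O_\phi=\{\phi<0\}$.

**Theorem 1.5.** $1^\circ$. *Let $b$ and $g$ be arbitrary. For a residual set of $\phi\in\mathfrak X$, formula* (0.1) *holds in $\mathcal O_\phi$ for almost every $E>0$.*

$2^\circ$. *Let $n=1$. There is $E_0>0$ such that* (0.1) *holds for almost every $E\in(0,E_0)$ in every Lipschitz polyhedron whose face normals lie outside $\mathbb R\mathbb Z^d$.*

## §2. Reduction to a lattice problem

**2.1. The matrices $T_Q(E)$.** Fix $E_*>0$; we consider $E<E_*$. Let $\mathfrak Q$ consist of $\mathbb R^d$, all half-spaces, and the sets $\Omega-x$ with $x\in\mathbb Z^d$ and $\varepsilon$ small. Let $\mathrm d_Q$ be the signed distance to $\partial Q$, positive in $Q$. Functions on $Q$ are extended by zero.

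We write $Q_j\to H$ if, on bounded sets, $Q_j$ is eventually the subgraph over the plane $\partial H$ of a function tending to zero in $C^1$.

Divide each cell $x+Y$ into $h^{-d}$ cubes of side $h$. Let $(Ju)(x)\in\mathbb C^r$, $r=nh^{-d}$, be the list of the integrals of $h^{-d/2}u$ over these cubes. Then $J^*J$ is an orthogonal projection.

For $Q\in\mathfrak Q$ and $u$ in the form domain,
$$\|u\|^2\le C(\|Ju\|^2+h^2\|\mathbf Du\|^2),$$
with $C$ independent of $h$. This is the Poincaré inequality in the small cubes. In the Neumann case one uses the cubes inside $Q$, and treats the remaining layer by integrating along transversal segments of length $Ch$.

The Gårding inequality is also uniform on $\mathfrak Q$. In the Neumann case this follows by dilating $\mathcal O$, and by dilating a ball for half-spaces. Hence we can fix $h$ and $\kappa$ so that
$$\mathfrak a_Q[u]+\kappa\|Ju\|^2\ge c\|\mathbf Du\|^2+(E_*+1)\|u\|^2 .$$
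Put $\mathcal M_Q=\mathcal A_Q+\kappa J^*J$, and define on $\ell^2(\mathbb Z^d;\mathbb C^r)$
$$T_Q(E)=\kappa J(\mathcal M_Q-E)^{-1}J^*-I .$$
This operator is holomorphic and uniformly bounded for $E$ near $[0,E_*]$. By periodicity, $T_{\mathbb R^d}(E)=W_E(\mathbf D)$ for some symbol $W_E$.

**Lemma 2.1.** *Let $E\in[0,E_*]$.*

$1^\circ$. *We have $n_+(T_\Omega)=N_\varepsilon(E\varepsilon^{-2})$. The symbol $W_E(k)$ is analytic in $(k,E)$, and*
$$n_+(W_E(k))=\#\{l:E_l(k)<E\},\qquad n_0(W_E(k))=\#\{l:E_l(k)=E\}.$$

$2^\circ$. $\partial_ET_Q\ge\kappa^{-1}(I+T_Q)^2$.

$3^\circ$. $|T_Q(x,y)-\hat W(x-y)|\le Ce^{-c(|x-y|+\mathrm d_Q(x)_+)}$. *If $\mathrm d_Q(x)\le-\sqrt d$, then $T_Q(x,y)=-\delta_{xy}$.*

$4^\circ$. *If $Q_j\to H$, then $T_{Q_j}\to T_H$ strongly, and the resolvents of $\mathcal A_{Q_j}$ and $\mathcal M_{Q_j}$ converge strongly.*

**Proof.** The counting formulas are the Birman–Schwinger principle, applied to $\mathcal A_\Omega$ and to each Bloch fiber. Statement $2^\circ$ follows from $\partial_ET_Q=\kappa J(\mathcal M_Q-E)^{-2}J^*$ and $J^*J\le I$.

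Let $\mathcal B_Q$ be $\mathcal A_Q$ or $\mathcal M_Q$. Let $\zeta$ be bounded and at distance at least $\theta\in(0,1]$ from $[0,\infty)$ or from $[E_*+1,\infty)$, respectively. Conjugation by exponential weights (the Combes–Thomas argument) gives
$$\|1_{x+Y}(\mathcal B_Q-\zeta)^{-1}1_{y+Y}\|_{L_2\to H^1(Q\cap(x+Y))}\le C\theta^{-1}e^{-c\theta|x-y|}.$$
Cut off the whole-space solution at distance $\mathrm d_Q(y)/2$ from $y$, and use it as an approximate solution in $Q$. This gives
$$\big\|\big((\mathcal B_Q-\zeta)^{-1}-(\mathcal B_{\mathbb R^d}-\zeta)^{-1}\big)1_{y+Y}\big\|\le C\theta^{-2}e^{-c\theta\,\mathrm d_Q(y)_+}.\tag{2.1}$$
These bounds imply $3^\circ$. Together with the bounded holomorphy in $E$, they also give the analyticity of $W$.

For $4^\circ$, note that the forms converge in the sense of Mosco. Indeed, the functions from $C_0^\infty(H)$, or from $C_0^\infty(\mathbb R^d)$ in the Neumann case, give a core for $H$ and are admissible for $Q_j$. Weak limits of sequences of bounded energy belong to the form domain for $H$, and the energy is lower semicontinuous. Mosco convergence implies strong resolvent convergence [Mo]. $\bullet$

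**2.2. Regular energies.** Call $E$ *regular* if for every $k$ there is $\mathbf e\in\mathbb R^d$ such that $\partial_{\mathbf e}W_E(k)$ is positive definite on $\operatorname{Ker}W_E(k)$. The next lemma is a version of the discreteness of thresholds due to Gérard and Nier [GN].

**Lemma 2.2.** *All but finitely many $E\in[0,E_*]$ are regular.*

**Proof.** The set of bad pairs $(k,E)$, $k\in[-\pi,\pi]^d$, is definable in the o-minimal structure $\mathbb R_{\rm an}$ [DD]. Its projection to the $E$-axis is therefore a finite union of points and intervals.

Suppose that there is an interval. By definable choice and piecewise smoothness of definable functions [D], there is a $C^1$ curve $(k(E),E)$ of bad pairs along which $n_0(W)$ is constant. Differentiation along the curve shows that $\partial_{k'(E)}W+\partial_EW$ vanishes as a form on the kernel. By Lemma 2.1($2^\circ$), the direction $\mathbf e=-k'(E)$ is good. This is a contradiction. $\bullet$

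We let $\mathcal T$ consist of the nonregular energies; the intervals $[E_*-1,E_*]$, $E_*\in\mathbb N$, are treated one at a time. From now on $E$ is regular and $W=W_E$.

Let $\Pi(k)$ be the projection onto $\operatorname{Ker}W(k)$. The same differentiation gives, for $k\in F_E^\circ$,
$$\Pi\,\partial_{\mathbf e}W\,\Pi=-(\mathbf e\cdot v)M,\qquad M:=\Pi\,\partial_EW\,\Pi\ge\kappa^{-1}\Pi .\tag{2.2}$$
Regularity and compactness imply $c\le|v|\le C$ on $F_E^\circ$. Also, $\det W\not\equiv0$. Otherwise all the forms $\partial_{\mathbf e}W$ would vanish on a nontrivial kernel over some open set.

If $\partial_{\mathbf e}W>0$ on the kernel at $k$, then $W^2+t\,\partial_{\mathbf e}W>0$ near $k$ for small $t>0$. Hence we can fix finitely many vectors $\mathbf e_j$, $|\mathbf e_j|\le1$, and smooth nonnegative functions $\beta_j,\gamma_j,\theta_j$ on $\mathbb T^d$ such that
$$\sum_j\beta_j=1,\qquad\theta_j\beta_j=\beta_j,\qquad\theta_j\gamma_j=0,\qquad W^2+\gamma_j+\partial_{\mathbf e_j}W\ge c>0\ \text{ on }\mathbb T^d.\tag{2.3}$$
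The same objects serve for all nearby energies.

**2.3. Sums over the boundary layer.** Write $\mathrm d=\mathrm d_\Omega$ and $\rho=\varepsilon^{1-d}$. The number of lattice points with $-\sqrt d<\mathrm d(x)\le t$ is at most $C\rho(1+t)$.

**Lemma 2.3.** *Let $\varphi$ be a function on $\mathfrak Q$ such that $|\varphi(Q)|\le C\langle\mathrm d_Q(0)\rangle^{-2}$, and $\varphi(Q)=0$ if $\mathrm d_Q(0)\le-\sqrt d$. Suppose that $\varphi(Q_j)\to\varphi(H(\nu,t))$ whenever $Q_j\to H(\nu,t)$ and $t\ne-\sqrt d$. Then*
$$\rho^{-1}\sum_{x\in\mathbb Z^d}\varphi(\Omega-x)\to\int_{\partial\mathcal O}\int_{\mathbb R}\varphi(H(\nu(X),t))\,dt\,dS(X).$$

**Proof.** Points with large $\mathrm d(x)$, or with $\varepsilon x$ near $Z$, contribute little. If $\varepsilon x\to X\notin Z$ and $\mathrm d(x)\to t$, then $\Omega-x\to H(\nu(X),t)$. So it suffices to show that the measures $\rho^{-1}\sum_x\delta_{(\varepsilon x,\mathrm d(x))}$ converge vaguely to $dS\,dt$ away from $Z$.

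After permuting and reflecting coordinates, locally $\mathcal O=\{X_1<\psi(X')\}$ with $\psi\in C^1$. Then
$$\mathrm d(x)=\nu_1\big(\varepsilon^{-1}\psi(\varepsilon x')-x_1\big)+o(1).$$
We need the numbers $\varepsilon^{-1}\psi(\varepsilon x')$ to be equidistributed modulo 1. On a box of fixed side they are within $o(1)$ of an affine function with slope $\nabla\psi$. By Condition 1.1, this slope almost everywhere has an irrational component. The Weyl sums over the box then tend to zero as its side grows. Dominated convergence completes the proof. $\bullet$

**Corollary 2.4.** *For $f\in C_0^\infty(-\infty,E_*)$,*
$$\rho^{-1}\Big(\operatorname{tr}f(\mathcal A_\Omega)-|\Omega|\int f\,d\mathcal N\Big)\to\int_{\partial\mathcal O}\mathfrak s_\nu(f)\,dS.$$

**Proof.** Take $\varphi(Q)=\operatorname{tr}(1_Yf(\mathcal A_Q)1_Y)-|Y\cap Q|\int f\,d\mathcal N$. Since $f(\mathcal M_Q)=0$, the Helffer–Sjöstrand formula gives
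$$f(\mathcal A_Q)=\frac\kappa\pi\int\bar\partial\tilde f(\zeta)\,(\mathcal A_Q-\zeta)^{-1}J^*J(\mathcal M_Q-\zeta)^{-1}\,d^2\zeta ,$$
where $\tilde f$ is an almost analytic extension of $f$. Split $J^*J$ into projections of rank $r$, one for each cell. The cell $x+Y$ contributes $O(|\operatorname{Im}\zeta|^{-1}e^{-c|x|})$ to the local trace of the integrand. Now (2.1) gives the decay of $\varphi$, and Lemma 2.1($4^\circ$) gives its continuity. $\bullet$

# Chapter 2. Proof of the two-term formula

## §3. Matrices with absorption

**3.1. Definitions.** Put
$$\Lambda=\{x\in\mathbb Z^d:\mathrm d(x)>-\sqrt d\},\qquad\eta(x)=(1+\mathrm d(x)_+)^{-2}.$$
Then $\sum_\Lambda\eta\le C\rho$. Let $P$ be the projection onto $\ell^2(\Lambda)$, and put $a_\Lambda=Pa(\mathbf D)P$. We have $T_\Omega=T\oplus(-I)$, where $T$ acts in $\ell^2(\Lambda)$.

Let $\mathfrak V$ be the class of families of matrices on $\Lambda$ such that
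$$|V(x,y)|\le C_l\,\eta(x)\eta(y)\langle x-y\rangle^{-l}\quad\text{for all }l.$$
This class is stable under multiplication by $a_\Lambda$ for smooth symbols $a$. It contains $\eta^2$, $T-W_\Lambda$, and $a_\Lambda a'_\Lambda-(aa')_\Lambda$. For $V\in\mathfrak V$ we have $\sum|V(x,y)|\le C\rho$ and $\|\eta^{-1}V\eta^{-1}\|\le C$.

A matrix $\mathcal L$ is called *absorbing* if
$$\mathcal L=a_\Lambda+V,\qquad a=W+w+i(W^2+\Gamma(k)),\qquad V\in\mathfrak V,\qquad\operatorname{Im}\mathcal L\ge c\eta^2 .$$
Here $w$ is a bounded real constant. The symbol $\Gamma>0$ is bounded in $C^\infty$, but *no uniform lower bound for $\Gamma$ is assumed*. Either $\Gamma$ is scalar, or the fiber is $\mathbb C^r\otimes\mathbb C^2$, with $W$ acting in the first factor and $\Gamma$ in the second. The main example is
$$\mathcal L(z,\zeta)=T+iT^2+z\eta^2+\zeta,\qquad\operatorname{Im}z>0,\quad\operatorname{Im}\zeta>0 .$$
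Constants may depend on $z$, locally uniformly. They do not depend on $\varepsilon$ or on bounded $\zeta$.

For an absorbing matrix,
$$\operatorname{Im}\mathcal L\ge c_1(\operatorname{Im}a_\Lambda+\eta^2).\tag{3.1}$$
The matrix $-\mathcal L^*$ is absorbing too, with $-W$ and $-\mathbf e_j$ in place of $W$ and $\mathbf e_j$. We write $\mathcal G=\mathcal L^{-1}$ and $\mathcal G_0=a(\mathbf D)^{-1}$.

If $\operatorname{Im}L\ge0$, let $\Phi(L)$ be the sum of the arguments of the eigenvalues of $L$. The arguments are taken in $[0,\pi]$, with $\arg0=\pi/2$. If $\operatorname{Im}L>0$, then $d\Phi=\operatorname{Im}\operatorname{tr}(L^{-1}dL)$. The quantity to be studied is
$$\Psi(\mathcal L)=\Phi(\mathcal L)-|\Lambda|\int\Phi(a(k))\,dk .$$

**3.2. Estimates for the Green matrix.** Lemmas 3.1 and 3.2 also hold for $a(\mathbf D)$ on the whole lattice, with $V=0$ and $\eta=0$.

Let $p(t)=(1+|t|)^{-1}$ for $t\le0$. For $t\ge0$, let $p(t)$ be either $(1+t)^{-1}$ or $(1+t/2)^{-1/2}$. Put $\psi(t)=\int_0^tp^2$. For the first choice, $\psi$ is bounded.

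**Lemma 3.1.** *Let $\mathcal L$ be absorbing, with $\Gamma\ge\gamma_j$. Evaluate $p$ and $\psi$ at $t=\mathbf e_j\cdot(x-x_0)/R$. If $R$ is a sufficiently large constant and $e^\psi u\in\ell^2$, then*
$$\|pe^\psi u\|^2\le C\operatorname{Im}(\mathcal Lu,e^{2\psi}u).$$

**Proof.** We have $|p'|\le p^2\le1$. Thus $p$ and $e^{\psi}$ change at most polynomially under translations. Taylor's formula gives, for some $l$,
$$e^{\psi(x)-\psi(y)}=1+R^{-1}\mathbf e_j\cdot(x-y)\,p(x)p(y)+O\big(R^{-2}\langle x-y\rangle^lp(x)p(y)\big).$$
By the Schur test and (3.1),
$$\operatorname{Im}(e^\psi\mathcal Le^{-\psi})\ge c_1\operatorname{Im}a_\Lambda+R^{-1}p(\partial_{\mathbf e_j}W)_\Lambda p+(c_1-CR^{-1})\eta^2-CR^{-2}p^2 .$$

Put $p_1=(c_1R)^{-1/2}p$ and $p_2=(1-p_1^2)^{1/2}$. Multiply the entries of $\operatorname{Im}a_\Lambda\ge0$ by
$$1=\sum_{i=1,2}\Big(p_i(x)p_i(y)+\tfrac12(p_i(x)-p_i(y))^2\Big).$$
This gives $c_1\operatorname{Im}a_\Lambda\ge R^{-1}p(\operatorname{Im}a_\Lambda)p-CR^{-2}p^2$. By (2.3), we conclude that $\operatorname{Im}(e^\psi\mathcal Le^{-\psi})\ge(cR^{-1}-CR^{-2})p^2$ for large $R$. $\bullet$

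**Lemma 3.2.** *Let $\mathcal L$ be absorbing. Let $0<h\le1$ and $|f(x)|\le h^d(1+h|x-x_0|)^{-d-1}$. Then $|(\mathcal Gf,f)|\le Ch^{d-1}$. Moreover, $|\mathcal G(x,y)|\le C$ for all $x,y$.*

**Proof.** Let $u=\mathcal Gf$, extended by zero. Put
$$\|u\|_*^2=\sup_{x_1,\ R'\ge1}\frac1{R'}\sum_{|x-x_1|\le R'}|u(x)|^2 .$$
Summation over dyadic annuli gives $\sum|f||u|\le Ch^{(d-1)/2}\|u\|_*$. Also, $\|\eta u\|^2\le C|(f,u)|$.

Put $u_j=\beta_j(\mathbf D)u$. Since $\beta_j\gamma_j=0$,
$$(a+i\gamma_j)(\mathbf D)u_j=\beta_j(\mathbf D)f',\qquad f'=f-Vu+(I-P)a(\mathbf D)u .$$
Apply Lemma 3.1 on the whole lattice, with bounded $\psi$. It bounds the mass of $u_j$ in any slab of width $R$ orthogonal to $\mathbf e_j$. A ball of radius $R'$ is covered by $CR'$ such slabs. Hence, for any $l$,
$$\|u_j\|_*^2\le C_l\sum_{x,y}\langle x-y\rangle^{-l}|f'(x)||u(y)|\le C\big(h^{(d-1)/2}\|u\|_*+\|\eta u\|^2\big).$$
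For the last term of $f'$ we used that $\langle x-y\rangle^{-2}\le C\eta(y)$ if $x\notin\Lambda$.

Summing over $j$ gives $\|u\|_*\le Ch^{(d-1)/2}$. Both assertions follow; for the second take $h=1$. $\bullet$

We shall often use the identities $-\operatorname{Im}\mathcal G=\mathcal G(\operatorname{Im}\mathcal L)\mathcal G^*=\mathcal G^*(\operatorname{Im}\mathcal L)\mathcal G$. If $\operatorname{Im}\mathcal L\ge y>0$, they give
$$\|\mathcal G\eta\|_2^2+\|\eta\mathcal G\|_2^2\le C\rho/y.\tag{3.2}$$

**3.3. Two model cases.** In the first case, waves move in one direction only.

**Lemma 3.3.** *Let $\mathcal L$ be absorbing, with $\Gamma\ge\gamma_j$. Let $\beta\ge0$ be a smooth scalar symbol. Then $|\Psi(\mathcal L+i\tau\beta_\Lambda)-\Psi(\mathcal L)|\le C\tau\rho$ for $0\le\tau\le1$.*

**Proof.** It suffices to bound the derivative in $\tau$. Thus we must show that
$$\operatorname{tr}(\beta_\Lambda\mathcal G)-|\Lambda|\int\beta\operatorname{tr}a^{-1}\,dk=O(\rho)$$
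for every absorbing matrix with $\Gamma\ge\gamma_j$. Put $V'=VP-Pa(\mathbf D)(I-P)$. Then
$$\mathcal G=P\mathcal G_0P-\mathcal GV'\mathcal G_0P,\qquad\sum\langle x-y\rangle^l|V'(x,y)|\le C_l\rho .$$
The entries of $\mathcal G_0$ are bounded. So the first term gives the integral, up to $O(\rho)$.

For the second term, use Lemma 3.1 with the unbounded $\psi$. The weight $\varpi=pe^\psi$ is of order $\langle t\rangle^{-1}$ for $t<0$ and of order $\langle t\rangle^{3/2}$ for $t>0$. Each column of $\mathcal G$ is bounded in $\ell^2$ with the weight $\varpi(t)$ centered at its source. The same holds for $\mathcal G_0^*$ with the weight $\varpi(-t)$. Since $\varpi(t)\varpi(-t)\ge c$, we obtain
$$|(\mathcal G_0\beta_\Lambda\mathcal G)(y,x)|\le C\langle x-y\rangle^l$$
for some $l$. Hence $\operatorname{tr}(V'\mathcal G_0\beta_\Lambda\mathcal G)=O(\rho)$. $\bullet$

In the second case, the spectral parameter stays away from the real axis. For $i-T$, the quantity $\Psi$ is defined with the symbol $i-W$.

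**Lemma 3.4.** *If $\operatorname{Im}\zeta\ge\tau>0$, then $|\Psi(\mathcal L(z,\zeta))|\le C_\tau\rho$. For fixed $z$ and $\tau$, the quantities*
$$\rho^{-1}\Psi(\mathcal L(z,i\tau)),\qquad\rho^{-1}\Psi(i-T),\qquad\rho^{-1}(|\Lambda|-|\Omega|)$$
*have limits as $\varepsilon\to0$. They are bounded locally uniformly in $E$.*

**Proof.** Since $\frac d{dt}\arg(\lambda+it)=\operatorname{Re}(\lambda+it)^{-1}$, we have
$$\Psi(\mathcal L)=-\sum_{x\in\Lambda}\operatorname{Re}\int_0^\infty\operatorname{tr}\big[(\mathcal L+it)^{-1}-(a(\mathbf D)+it)^{-1}\big](x,x)\,dt .$$
Here $\mathcal L$ may be replaced by its natural extension $T_\Omega+iT_\Omega^2+z\eta^2+\zeta$ to the whole lattice.

The symbol $(a+it)^{-1}$ is smooth, with derivatives $O_\tau(\langle t\rangle^{-1})$. By the resolvent identity, the integrand is $O_\tau(\eta(x)^2\langle t\rangle^{-2})$. For $\zeta=i\tau$, the summand has the form $\varphi(\Omega-x)$, and $\varphi$ is continuous by Lemma 2.1($4^\circ$). So Lemma 2.3 applies.

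The proof for $i-T$ is the same. For the last quantity take $\varphi(Q)=1_{\{\mathrm d_Q(0)>-\sqrt d\}}-|Y\cap Q|$. $\bullet$

**3.4. Comparison with the model case.**

**Lemma 3.5.** *Let $\mathcal L=\mathcal L(z,\zeta)$ and $0<\tau\le1$. Then*
$$|\Psi(\mathcal L+i\tau)-\Psi(\mathcal L)|\le C\tau\rho+C\sup\big|\operatorname{tr}V_*(\mathbf L_s^{-1}-\mathbf L_*^{-1})\big|\le C\rho .\tag{3.3}$$
*The supremum is over certain $V_*\in\mathfrak V$ and certain absorbing matrices $\mathbf L_s$, $\mathbf L_*$, with uniform constants. They satisfy $\|\mathbf L_s-\mathbf L_*\|\le\tau$, and their imaginary parts are at least $(\operatorname{Im}z)\eta^2+\operatorname{Im}\zeta$.*

**Proof.** We add the terms $i\tau(\beta_j)_\Lambda$ one at a time. Let $\mathcal L'$ be the matrix before the $j$th step, and omit the index $j$. Let $\pi_s$ be the projection of $\mathbb C^2$ onto $(\cos s,\sin s)$, where $0\le s\le\pi/2$. Put
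$$\mathbf L_*=\operatorname{diag}(\mathcal L',\ \mathcal L'+i\gamma_\Lambda),\qquad\mathbf L_s=\mathbf L_*+i\tau\beta_\Lambda\otimes\pi_s,\qquad\Theta=\theta_\Lambda\otimes\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Since $\gamma=0$ on $\operatorname{supp}\beta$, the eigenvalues of the symbol of $\mathbf L_s$ do not depend on $s$.

Since $\theta\gamma=0$, the matrix $V_*=[\Theta,\mathbf L_*]$ belongs to $\mathfrak V$. It is off-diagonal with respect to $\mathbb C^2$, so $\operatorname{tr}V_*\mathbf L_*^{-1}=0$. Since $\theta\beta=\beta$,
$$[\Theta,\mathbf L_s]=V_*+\partial_s\mathbf L_s+\tau V_s,\qquad V_s\in\mathfrak V .$$
Also, $\operatorname{tr}([\Theta,\mathbf L_s]\mathbf L_s^{-1})=0$. By Lemma 3.2,
$$\partial_s\Psi(\mathbf L_s)=-\operatorname{Im}\operatorname{tr}V_*(\mathbf L_s^{-1}-\mathbf L_*^{-1})+O(\tau\rho)=O(\rho).$$
On the other hand, $\Psi(\mathbf L_0)-\Psi(\mathbf L_{\pi/2})$ equals
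$$\big[\Psi(\mathcal L'+i\tau\beta_\Lambda)-\Psi(\mathcal L')\big]-\big[\Psi(\mathcal L'+i\gamma_\Lambda+i\tau\beta_\Lambda)-\Psi(\mathcal L'+i\gamma_\Lambda)\big].$$
The second bracket is $O(\tau\rho)$ by Lemma 3.3. Summing over $j$ gives (3.3). $\bullet$

## §4. The first step of the proof. Intermediate scales

In §4 and §5 we assume (1.2). We consider sequences $\varepsilon\to0$ and pass to subsequences freely.

**4.1. Wigner measures.** We use two scalings, each with a small parameter $\sigma$ and a slow variable $\Xi$.

- On the *outer scale*, $\sigma=\varepsilon$ and $\Xi(x)=\varepsilon x\in\mathbb R^d$.
- On an *inner scale*, $\varepsilon\ll\sigma\to0$ and $\Xi(x)=(\varepsilon x,\sigma\mathrm d(x))\in\mathbb R^d\times(0,\infty)$.

Let $U$ be Hilbert–Schmidt operators with values in $\ell^2(\mathbb Z^d)$ such that
$$UU^*\le-C\operatorname{Im}\mathcal G,\qquad\|W(\mathbf D)U\|_2^2\le C\rho,\tag{4.1}$$
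where $\mathcal G$ is the inverse of an absorbing matrix or of $a(\mathbf D)$. By (3.1), the second bound holds whenever $\operatorname{Im}(\mathcal LU,U)\le C\rho$.

By Lemma 3.2, the entries of $UU^*$ are bounded. Therefore
$$|(KU,U)|\le C\sum_{x,y}|K(x,y)|\tag{4.2}$$
for any matrix $K$. In particular, commutators of $\varphi(\Xi)$ with smooth symbols are negligible in the following limit. Along a subsequence there is a nonnegative matrix measure $\mu$ such that
$$\frac\sigma\rho\,\big(\varphi(\Xi)\beta(\mathbf D)U,U\big)\to\int\varphi\operatorname{tr}(\beta\,d\mu)$$
for continuous compactly supported $\varphi$ and smooth matrix symbols $\beta$.

This is the usual construction [GMMP]. It applies jointly to several operators $U$, and the mixed measures satisfy the Cauchy–Schwarz inequality.

By (4.1), $\mu$ is carried by $F_E$, and $\mu=\Pi\mu\Pi$. Apply Lemma 3.2 to the Fourier coefficients of a cutoff to a ball of radius $h$ in $\mathbb T^d$. It shows that, locally in $\Xi$, such a ball has $\mu$-measure $O(h^{d-1})$. By (1.2), $\mu$ is therefore carried by $F_E^\circ$. On the outer scale the same estimate gives
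$$\operatorname{tr}\mu\le C\,dX\,d\mathcal H^{d-1}(k).\tag{4.3}$$

Define the *flux* $\mathfrak m=|v|\operatorname{tr}(M\mu)$. It is comparable to $\operatorname{tr}\mu$. By (2.2),
$$\operatorname{tr}(\nabla_ka\,d\mu)=-\mathbf n\,d\mathfrak m$$
when $\Gamma$ is constant, and $\operatorname{tr}(\nabla_kW\,d\mu)=-\mathbf n\,d\mathfrak m$ in all cases.

For $a=A+iB$ with Hermitian $A,B$, and for a real function $\varphi$, we have the identity
$$\operatorname{Im}(a(\mathbf D)u,\varphi^2u)=(B(\mathbf D)\varphi u,\varphi u)+\tfrac1{2i}([\varphi^2,A(\mathbf D)]u,u)+\tfrac12([\varphi,[\varphi,B(\mathbf D)]]u,u).\tag{4.4}$$
For slowly varying $\varphi$, the leading part of $\frac1{2i}[\varphi^2,A(\mathbf D)]$ is $\frac12\nabla\varphi^2\cdot(\nabla_kW)(\mathbf D)$.

**4.2. Orthogonality of incoming and outgoing waves.**

**Proposition 4.1.** *Let $\mathcal L$ be absorbing, with $\operatorname{Im}\mathcal L\ge y$, where $y/\varepsilon\to\infty$. Let $\varepsilon\ll\sigma\to0$ and $V_*\in\mathfrak V$. Then*
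$$\operatorname{tr}V_*\big(\mathcal L^{-1}-(\mathcal L+i\sigma)^{-1}\big)=o(\rho).$$

**Proof.** Put
$$U_+=\mathcal L^{-1}\eta,\qquad U_-=(\mathcal L^*-i\sigma)^{-1}\eta,\qquad V_0=\eta^{-1}V_*\eta^{-1}.$$
The trace equals $i\sigma(U_+,U_-V_0^*)$. Both $U_\pm$ satisfy (4.1).

Put $\varpi=1+c\sigma\mathrm d_+$ with small $c$. Conjugation by $\varpi$ changes $\mathcal L$ by at most $\sigma/2$ in norm. Hence
$$\sigma\|\varpi U_-\|_2^2\le C\sum_\Lambda\eta^2\varpi^2\le C\rho .$$
By (4.2), a set $S\subset\Lambda$ therefore contributes at most $C(\sigma\rho^{-1}\sum_S\varpi^{-2})^{1/2}$ to $\sigma\rho^{-1}(U_+,U_-V_0^*)$. This is small when $S$ is the set where $\sigma\mathrm d$ is small, or where $\sigma\mathrm d$ is large, or where $\varepsilon x$ is near $Z$.

Since $V_0$ is bounded, it suffices to prove that the inner measures $\mu_\pm$ of $U_\pm$ are mutually singular on $(\partial\mathcal O\setminus Z)\times(0,\infty)\times F_E^\circ$.

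Apply (4.4) to the columns of $\beta(\mathbf D)U_+$, with $\beta$ real and scalar, and with $\varphi=\phi(\varepsilon x)\chi(\sigma\mathrm d)$. Here $\phi\in C_0^\infty(\mathbb R^d\setminus Z)$. The function $\chi\ge0$ is smooth and nondecreasing, vanishes near $(-\infty,0]$, and is constant near $+\infty$. We have
$$a(\mathbf D)U_+=\eta-VU_++(I-P)a(\mathbf D)U_+ ,$$
and $\varphi$ vanishes for $\mathrm d<c/\sigma$. So the left side of (4.4) is $o(\rho)$, by (4.2) and Lemma 3.2.

By (3.2), the terms containing differences of $\phi$ are $O(\varepsilon\|U_+\|_2^2)=O(\varepsilon\rho/y)=o(\rho)$. The remaining part of the double commutator is $O(\sigma\rho)$. On the support of $\phi\chi'$ we have $\nabla\mathrm d=-\nu+o(1)$. Passing to the limit, we obtain
$$\int\phi^2\beta^2(\chi^2)'\,(\mathbf n\cdot\nu)\,d\mathfrak m_+\le0 .$$
Since $\phi$, $\beta$, $\chi$ are arbitrary, $\mu_+\{\mathbf n\cdot\nu>0\}=0$.

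Now repeat the argument for $U_-$ and the matrix $-\mathcal L^*+i\sigma$. The commutator changes sign, and the first term on the right of (4.4) is at least $\sigma\|\varphi u\|^2$. We obtain
$$2\int\phi^2\beta^2\chi^2\,d\operatorname{tr}\mu_-\le\int\phi^2\beta^2(\chi^2)'\,(\mathbf n\cdot\nu)\,d\mathfrak m_- .$$
Hence $\mu_-\{\mathbf n\cdot\nu\le0\}=0$, and the two measures are mutually singular. $\bullet$

**Corollary 4.2.** *For fixed $z$ and any $\delta>0$ there are $K,\tau>0$ such that*
$$\limsup_{\varepsilon\to0}\rho^{-1}\big|\Psi(\mathcal L(z,iK\varepsilon))-\Psi(\mathcal L(z,i\tau))\big|\le\delta .$$

**Proof.** Otherwise there are sequences $\varepsilon\ll y\to0$ and $0<\tau\to0$ along which $\Psi(\mathcal L(z,iy)+i\tau)-\Psi(\mathcal L(z,iy))$ is not $o(\rho)$. Use Lemma 3.5, and put $\sigma=(\tau+y)^{1/2}$.

By Proposition 4.1, we may replace $\mathbf L_s$ and $\mathbf L_*$ in (3.3) by $\mathbf L_s+i\sigma$ and $\mathbf L_*+i\sigma$, with an error $o(\rho)$. By the resolvent identity and (3.2), the resulting trace is $O(\tau\rho/\sigma)=o(\rho)$. This is a contradiction. $\bullet$

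## §5. The second step of the proof. The scale of the domain

**Proposition 5.1.** *Let Condition 1.3 hold. Fix $z$ and $\zeta$ in the upper half-plane, and let $\mathcal L=\mathcal L(z,\varepsilon\zeta)$. Then*
$$\varepsilon^d\operatorname{tr}(\mathcal G-P\mathcal G_0P)\to0.$$

The entries of $\mathcal G$ and $\mathcal G_0$ are bounded. So it suffices to prove that
$$\varepsilon^d\operatorname{tr}\alpha(\varepsilon x)^2(\mathcal G-\mathcal G_0)\to0$$
for real $\alpha\in C_0^\infty(B)$, where $B$ is a ball with $3B\subset\mathcal O$.

**5.1. Reduction to returning waves.** Let $h>0$. Choose finitely many operators $\chi_j=\alpha_j(\varepsilon x)\alpha_j'(\mathbf D)$ with smooth real factors such that $\sum\chi_j\chi_j^*=\alpha^2$. We require the cells $C_j=\operatorname{supp}\alpha_j\times\operatorname{supp}\alpha_j'\subset B\times\mathbb T^d$ to have diameter at most $h$. Put
$$f_j=\varepsilon^{1/2}\chi_j,\qquad U_j=\mathcal Gf_j,\qquad U_j^0=\mathcal G_0f_j,\qquad U_j^1=\mathcal G_0^*f_j,\qquad U_j'=U_j-U_j^0 .$$
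We have to estimate $\rho^{-1}\sum_j(U_j',f_j)$.

Denote the outer fluxes of these operators by $\mathfrak m_j,\mathfrak m_j^0,\mathfrak m_j^1,\mathfrak m_j'$. By (4.3), we may identify them with their densities. We have
$$\sum_jU_jU_j^*=\varepsilon\mathcal G\alpha^2\mathcal G^*\le-C\operatorname{Im}\mathcal G,\qquad\sum_j\operatorname{Im}(\mathcal LU_j,U_j)\le C\rho,$$
and similarly for $U_j^0$ and $U_j^1$. Hence, with $C$ independent of $h$,
$$\sum_j(\mathfrak m_j+\mathfrak m_j^0+\mathfrak m_j^1)\le C,\qquad\sum_j\int d\mathfrak m_j^1\le C,\qquad\sum_j\|\eta U_j\|_2^2\le C\rho.\tag{5.1}$$

Apply (4.4) with $\varphi=\phi(\varepsilon x)$ and a momentum cutoff, supported away from the source. This gives the transport inequality
$$\mathbf n\cdot\nabla_X\mathfrak m\le-c\,\mathfrak m\tag{5.2}$$
in the sense of distributions. It holds

- for $\mathfrak m_j$ in $\mathcal O$, outside $C_j$;
- for $\mathfrak m_j^0$ in $\mathbb R^d$, outside $C_j$;
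- for $\mathfrak m_j^1$ in $\mathbb R^d$, outside $C_j$, with $-\mathbf n$ in place of $\mathbf n$;
- for $\mathfrak m_j'$ everywhere in $\mathcal O$.

The densities are bounded. So $\mathfrak m_j^0$ vanishes at points whose backward ray misses $C_j$, and $\mathfrak m_j^1$ vanishes on lines that miss $C_j$. On almost every chord, $\mathfrak m_j$ has an initial value $\mathfrak m_j^{\rm in}(\mathfrak c)$ and a final value $\mathfrak m_j^{\rm fin}(\mathfrak c)$.

Let $\mathfrak c$ meet $C_j$. Before $\mathfrak c$ enters $B$ we have $\mathfrak m_j^0=0$, and so $\mathfrak m_j'=\mathfrak m_j$ there. By (5.2), $\mathfrak m_j'\le\mathfrak m_j^{\rm in}(\mathfrak c)$ along the whole chord.

Take $\phi\in C_0^\infty(2B)$ equal to 1 on $B$, and write $\phi$ for $\phi(\varepsilon x)$. Since $f_j=\phi\,a(\mathbf D)^*U_j^1$,
$$(U_j',f_j)=(\phi\,a(\mathbf D)U_j',U_j^1)+(U_j',[\phi,a(\mathbf D)^*]U_j^1).$$
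The first term is $o(\rho)$, because $\phi\,a(\mathbf D)U_j'=-\phi VU_j$ and $\|\phi V\|=O(\varepsilon^4)$. After division by $\rho$, the second term converges to an integral over $2B$ against the mixed measure of $U_j'$ and $U_j^1$. The Cauchy–Schwarz inequality and (5.1) give
$$\limsup\Big|\rho^{-1}\sum_j(U_j',f_j)\Big|^2\le C\sum_j\int_{\{\mathfrak c\text{ meets }C_j\}}\mathfrak m_j^{\rm in}\,d\mathfrak c .\tag{5.3}$$

**5.2. An inequality for reflected fluxes.** For a function $\psi(X,k)$, let $\psi^{\rm in}(\mathfrak c)$ and $\psi^{\rm fin}(\mathfrak c)$ be its values at the two ends of a chord.

**Lemma 5.2.** *Let $0<\delta<1$. Let $\psi:(\partial\mathcal O\setminus Z)\times\mathbb T^d\to[0,1]$ be a Borel function such that*
$$|\psi(X,k+s\nu(X))-\psi(X,k)|\le\delta^2|s|.$$
*Then*
$$\int(\psi^{\rm in})^2\mathfrak m_j^{\rm in}\,d\mathfrak c\le\int(\psi^{\rm fin})^2\mathfrak m_j^{\rm fin}\,d\mathfrak c+\omega(\delta)\,b_j .\tag{5.4}$$
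*Here $\sum_jb_j\le C$, and $\omega(\delta)\to0$ as $\delta\to0$. Neither $C$ nor $\omega$ depends on $\psi$ or $h$.*

**Proof.** Put $b_j=\lim\rho^{-1}\|\eta U_j\|_2^2+\int(\mathfrak m_j^{\rm in}+\mathfrak m_j^{\rm fin})\,d\mathfrak c$. By (5.1), $\sum b_j\le C$.

*Approximation.* Average $\psi(X,k+s\nu(X))$ in $s$ against $\delta K(\delta s)$. Here $K\ge0$ is a Schwartz function of integral one whose Fourier transform is supported in $(-\frac12,\frac12)$. This changes $\psi$ by $O(\delta)$. It also removes the Fourier modes $q$ with $|q\cdot\nu(X)|\ge\delta/2$.

Next take Fejér means in $k$. They converge in $L_1(\mathbb T^d)$ and keep the Lipschitz bound in the direction $\nu$. Hence they converge in measure on hypersurfaces transversal to $\nu$. Finally, average in $X$ by a fine partition of unity, and cut off a small neighborhood of $Z$.

So it suffices to consider finite sums
$$\psi=\sum_q\psi_q(X)e^{-iq\cdot k},\qquad0\le\psi\le1,\qquad\psi_q\in C_0^\infty(\mathbb R^d\setminus Z),$$
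such that $|q\cdot\nu|<\delta$ on $\operatorname{supp}\psi_q\cap\partial\mathcal O$. We multiply $\psi$ by a cutoff $\vartheta(X)$ which equals 1 near $\partial\mathcal O$ and is supported in a thin neighborhood of $\partial\mathcal O$.

*The commutator.* Let $(S_qu)(x)=u(x-q)$ and $G=\sum_q(\vartheta\psi_q)(\varepsilon x)S_q$. Then $\|G\|\le1+o(1)$. For thin $\vartheta$ and small $\varepsilon$,
$$G(x,y)=0\quad\text{if }|\mathrm d(x)-\mathrm d(y)|>\delta .\tag{5.5}$$
Extend $\mathcal L$ to the whole lattice as in Lemma 3.4, and write $\mathcal L=\sum_qL_q(x)S_q$. We still have $\mathcal LU_j=f_j$. Since $Gf_j=0$ and $\operatorname{Im}\mathcal L\ge0$,
$$0\le\operatorname{Im}([\mathcal L,G]U_j,GU_j),\qquad[\mathcal L,G]=\sum_q[L_q,G]S_q+\sum_qL_q[S_q,G].\tag{5.6}$$

We claim that, for every $l$,
$$\|\eta^{-1}[L_q,G]\eta^{-1}\|\le(\omega_l(\delta)+o(1))\langle q\rangle^{-l},\qquad\omega_l(\delta)\to0\ \text{ as }\delta\to0 .$$
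Cut the lattice into the layers $i\delta\le\mathrm d<(i+1)\delta$, $i\in\mathbb Z$. By (5.5), $G$ is block tridiagonal. So it suffices to estimate the commutator on three adjacent layers.

By Lemma 2.1($3^\circ$),
$$L_q=\hat a(q)+z\eta^2\delta_{q0}+O(e^{-c(|q|+\mathrm d_+)}),$$
and $L_q$ is constant outside $\Lambda$. The relative oscillation of $\eta^2$ on three layers is $O(\delta)$. The exponential term is small compared with $\eta^2\langle q\rangle^{-l}$ when $|q|+\mathrm d_+$ is large.

For bounded $|q|+|\mathrm d|$ we use Lemma 2.1($4^\circ$). On the support of $G$ it gives
$$L_q(x)=\ell_q(\nu(\varepsilon x),\mathrm d(x))+o(1).$$
Here $\ell_q(\nu,t)$ is the corresponding continuous half-space coefficient, and $\nu$ is extended continuously off $\partial\mathcal O\setminus Z$. On three layers, this is uniformly close to $\ell_q(\nu(\varepsilon x),i\delta)$, which commutes with $G$ up to $o(1)$. The claim follows.

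Thus the first sum in (5.6) contributes at most $(\omega(\delta)+o(1))\|\eta U_j\|_2^2$. In the second sum we may replace $L_q$ by $\hat a(q)$; by (4.2), the error is $O(\varepsilon\rho)$. The leading symbol of $[a(\mathbf D),G]$ is $-i\varepsilon\nabla_ka\cdot\nabla_X(\vartheta\psi)$. Dividing (5.6) by $\rho$ and passing to the limit, we obtain
$$\int\mathbf n\cdot\nabla_X(\vartheta\psi)^2\,d\mathfrak m_j\ge-\omega(\delta)\,b_j .$$
Integrate by parts along each chord, where $\mathfrak m_j$ is bounded and is monotone outside $B$. Then shrink the support of $\vartheta$. Dominated convergence gives (5.4). $\bullet$

**5.3. Completion of the proof of Proposition 5.1.** Consider chains of chords $\mathfrak c_1,\dots,\mathfrak c_N$ in which $\mathfrak c_1$ meets $C_j$ and $\mathfrak c_{i+1}$ follows $\mathfrak c_i$, with parameter $s_i$ in (1.3). Such a chain *reaches* $(X,k)$ if $\mathfrak c_N$ ends at $X$ and $k=k_N+s_N\nu(X)$ for some $s_N$. Its *cost* is $N-1+\sum_{i=1}^N|s_i|$.

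Let $r_j(X,k)$ be the infimum of the costs of chains reaching $(X,k)$. Put $\psi_j=\min(1,\delta^2r_j)$. The sets $\{r_j<t\}$ are $\sigma$-compact, so $\psi_j$ is Borel. It satisfies the hypothesis of Lemma 5.2.

If $\mathfrak c$ meets $C_j$, then $\psi_j^{\rm fin}=0$. Otherwise $\psi_j^{\rm fin}\le\psi_j^{\rm in}+\delta^2$, and (5.2) gives $\mathfrak m_j^{\rm fin}\le e^{-c|\mathfrak c|}\mathfrak m_j^{\rm in}$, where $|\mathfrak c|$ is the length. Substitute these bounds in (5.4) and sum over $j$:
$$\sum_j\int(\psi_j^{\rm in})^2(1-e^{-c|\mathfrak c|})\,\mathfrak m_j^{\rm in}\,d\mathfrak c\le C(\omega(\delta)+\delta^2).\tag{5.7}$$
The lengths of the chords that meet $B$ are bounded from below.

Call a chord $\mathfrak c$ *bad* if it is the last member of a chain $\mathfrak c_1,\dots,\mathfrak c_N,\mathfrak c$ with the following properties. First, $N\ge1$ and $N-1+\sum|s_i|\le\delta^{-2}$. Second, the parts of $\mathfrak c_1$ and $\mathfrak c$ in $\overline B\times\mathbb T^d$ are at distance at most $h$.

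If $\mathfrak c$ meets $C_j$ and is not bad, then $\psi_j^{\rm in}(\mathfrak c)=1$. By (5.1) and (5.7), the right side of (5.3) is at most
$$C\big(\omega(\delta)+\delta^2+\operatorname{meas}\{\text{bad chords}\}\big).\tag{5.8}$$

Fix $\delta$. For a given chord there are only finitely many chains with the first property. Indeed, let a chord start at $(X,k)$. The analytic function $s\mapsto\det W(k-s\nu(X))$ is not identically zero, because $\mathbf n(k)\cdot\nu(X)\ne0$. So the chord has finitely many predecessors with bounded $|s|$.

If $\mathfrak c$ is not periodic, then $\mathfrak c_1\ne\mathfrak c$ in each of these chains. The parts of distinct chords in $\overline B\times\mathbb T^d$ are disjoint compact sets. Hence $\mathfrak c$ is not bad for small $h$.

By Condition 1.3, the measure in (5.8) tends to zero as $h\to0$. The left side of (5.3) does not depend on $h$ or $\delta$. Letting $h\to0$ and then $\delta\to0$ proves the proposition. $\bullet$

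## §6. Completion of the proofs of Theorems 1.2 and 1.4

**6.1. The regularized remainder.** For $\operatorname{Im}z>0$ put
$$h_\varepsilon(z)=\rho^{-1}\Psi(\mathcal L(z,\varepsilon z)).$$
These functions are harmonic. By Lemmas 3.4 and 3.5 (with $\tau=1$), they are bounded locally uniformly in $z$ and in regular $E$.

*If* (1.2) *and Condition 1.3 hold, then $h_\varepsilon(z)$ converges as $\varepsilon\to0$.* Indeed,
$$\rho^{-1}d_\zeta\Psi(\mathcal L(z,\varepsilon\zeta))=\operatorname{Im}\big(\varepsilon^d\operatorname{tr}(\mathcal G-P\mathcal G_0P)\,d\zeta\big).$$
This is bounded, and it tends to zero by Proposition 5.1. Integrating from $\zeta=z$ to $\zeta=iK$, we find that
$$h_\varepsilon(z)-\rho^{-1}\Psi(\mathcal L(z,iK\varepsilon))\to0\quad\text{for every }K>0 .$$
By Corollary 4.2 and Lemma 3.4, $h_\varepsilon(z)$ satisfies the Cauchy criterion.

**6.2. Removal of the absorption.** Put $L_0=T+iT^2$ and $\varpi=\eta^2+\varepsilon$. Then $\mathcal L(z,\varepsilon z)=L_0+z\varpi$. Let $\lambda_i$ be the eigenvalues of $\varpi^{-1/2}L_0\varpi^{-1/2}$; they satisfy $\operatorname{Im}\lambda_i\ge0$.

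Congruence by a positive matrix preserves both strict dissipativity and the argument of the determinant. Hence
$$\Phi(L_0+z\varpi)=\sum_i\arg(\lambda_i+z).$$
For $0<t\le1$ put
$$q_\varepsilon(t)=-\frac t\rho\operatorname{Im}\operatorname{tr}\big(\varpi(L_0+it\varpi)^{-1}\big)\ \ge\ \frac1\rho\sum_i\frac{t^2}{|\lambda_i+it|^2}.$$
In particular, $n_0(T)\le\rho\,q_\varepsilon(t)$.

For $\operatorname{Im}\lambda\ge0$ we have
$$|\arg\lambda-2\arg(\lambda+it)+\arg(\lambda+2it)|\le Ct^2|\lambda+it|^{-2}.$$
This is trivial if $|\lambda+it|\le2t$. Otherwise the left side equals $|\operatorname{Im}\log(1+t^2(\lambda+it)^{-2})|$.

Letting $z=is\to0$ shows that
$$\sum_i\arg\lambda_i=\pi n_-(T)+\operatorname{tr}\arctan T+O(n_0(T)).$$
Also, $\operatorname{tr}\arctan T=\Phi(i-T)-\frac\pi2r|\Lambda|$.

The corresponding identities hold for the symbols, and $n_0(W(k))=0$ almost everywhere. By Lemma 3.2 on the whole lattice, $\int\operatorname{tr}(W+iW^2+\zeta)^{-1}dk$ is bounded for small $\zeta$ in the upper half-plane. Therefore
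$$\int\big[\Phi(W+iW^2+\varepsilon z)-\Phi(W+iW^2)\big]\,dk=O(\varepsilon|z|).$$

Combining these facts with Lemma 2.1($1^\circ$), we obtain
$$\mathcal R_\varepsilon(E)=\frac{|\Lambda|-|\Omega|}\rho\,\mathcal N(E)+\frac1\pi\Big(\frac{\Psi(i-T)}\rho-2h_\varepsilon(it)+h_\varepsilon(2it)\Big)+O(q_\varepsilon(t)+t),\tag{6.1}$$
$$q_\varepsilon(t)=-t\,\partial_{\operatorname{Re}z}h_\varepsilon(it)+O(t).\tag{6.2}$$
The constants in the $O$-terms do not depend on $t$ or $\varepsilon$, and are locally uniform in regular $E$.

**Proof of Theorem 1.2.** Take $t=1$ in (6.1) and (6.2). This shows that $\mathcal R_\varepsilon$ is locally uniformly bounded. For $\varphi$ and $f$ as in the theorem,
$$\int\varphi\,\mathcal R_\varepsilon\,dE=\rho^{-1}\Big(\operatorname{tr}f(\mathcal A_\Omega)-|\Omega|\int f\,d\mathcal N\Big).$$
It remains to apply Corollary 2.4, after cutting $f$ off on the negative half-axis. $\bullet$

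**6.3. Averaging over the energy.**

**Lemma 6.1.** *For any compact interval $\Delta$ of regular energies, $\int_\Delta q_\varepsilon(t)\,dE\le Ct$.*

**Proof.** By Lemma 2.1($2^\circ$), for small $y>0$,
$$\operatorname{Im}L_0(E+iy)=T^2+y\,\partial_ET+O(y^2)\ge T^2+y\kappa^{-1}(I+T)^2-Cy^2\ge cy .$$
Hence $\mathsf g(E)=\operatorname{tr}(\varpi(L_0(E)+it\varpi)^{-1})$ extends holomorphically to a strip above the real axis. There it satisfies $|\mathsf g|\le C\rho/\operatorname{Im}E$.

Let $\chi\ge0$ be a smooth cutoff equal to 1 on $\Delta$. Stokes' formula with an almost analytic extension of $\chi$ gives $|\int\chi\,\mathsf g\,dE|\le C\rho$. Since $-\operatorname{Im}\mathsf g\ge0$ on the real axis, the lemma follows. $\bullet$

**Proof of Theorem 1.4.** Let $\mathcal E$ be the set of $E\in\Delta$ at which (1.2) and Condition 1.3 hold. For $E\in\mathcal E$, the harmonic functions $h_\varepsilon$ converge together with their derivatives. By (6.1), (6.2) and Lemma 3.4,
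$$\limsup_{\varepsilon\to0}\mathcal R_\varepsilon(E)-\liminf_{\varepsilon\to0}\mathcal R_\varepsilon(E)\le C\Big(\liminf_{j\to\infty}q_{1/j}(t)+t\Big).$$
The right side is measurable in $E$. By Lemma 6.1 and Fatou's lemma, its integral over $\Delta$ is at most $Ct$. Since $t$ is arbitrary, $\mathcal R_\varepsilon(E)$ converges for almost every $E\in\mathcal E$.

On the measurable set where the bounded sequence $\mathcal R_{1/j}$ converges, its limit coincides almost everywhere with the weak-$*$ limit $\Sigma$. Finally, countably many intervals $\Delta$ cover $(0,\infty)\setminus\mathcal T$. $\bullet$

# Chapter 3. Verification of the nonperiodicity condition

## §7. Proof of Theorem 1.5

**7.1. Generic domains.** We now let $E$ vary. A periodic chord in $\mathcal O_\phi$ gives a *closed polygon*. By this we mean data $(X_i,k_i,s_i,t_i)$, $i\in\mathbb Z/N\mathbb Z$, such that
$$\phi(X_i)=0,\qquad k_i\in F_E^\circ,\qquad X_{i+1}-X_i=t_iv(k_i),\qquad k_i-k_{i-1}=s_i\nabla\phi(X_i)+2\pi q_i .$$
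Here $t_i>0$, $q_i\in\mathbb Z^d$, and each side is transversal to $\partial\mathcal O_\phi$ at both ends. We do not require the sides to lie in $\mathcal O_\phi$.

For $l\in\mathbb N$, restrict the polygons as follows. The numbers $N$, $|s_i|$, $1/t_i$, and the reciprocals of $|v\cdot\nabla\phi|$ at the ends of the sides are at most $l$. The pairs $(k_i,E)$ lie in the $l$th set of a compact exhaustion of $\{(k,E):k\in F_E^\circ\}$.

Let $\mathcal P_l(\phi)$ be the set of $(X,k_1,E)$, $X\in[X_1,X_2]$, arising from such polygons. We measure it by $dX\,dk_1$. It is compact and depends upper semicontinuously on $\phi\in C^1$. So the sets $\{\phi:\operatorname{meas}\mathcal P_l(\phi)<1/j\}$ are open in $\mathfrak X$.

To show that they are dense, we prove the following. *For any $D\ge2l$, almost every polynomial $\phi\in\mathfrak X$ of degree at most $D$ satisfies $\operatorname{meas}\mathcal P_l(\phi)=0$.*

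Suppose not. By transversality and the implicit function theorem, near any polygon the relations determine $(X_i,k_i)$ successively as analytic functions of $(\phi,X_1,k_1)$. For fixed $\phi$ and $E$, each map $(X_1,k_1)\mapsto(X_i,k_i)$ is a local diffeomorphism of $\partial\mathcal O_\phi\times F_E^\circ$.

Countably many such charts cover all polygons. In one of them the polygon closes on a set of positive measure. By analyticity, it closes identically in that chart. On this family consider the action
$$S=\sum_i\big(k_i\cdot(X_{i+1}-X_i)+2\pi q_i\cdot X_i\big)=-\sum_is_i\,X_i\cdot\nabla\phi(X_i).\tag{7.1}$$

Let a dot denote a variation. We have $v(k_i)\cdot\dot k_i=\dot E$ and $\nabla\phi(X_i)\cdot\dot X_i=-\dot\phi(X_i)$. Therefore
$$\dot S=\Big(\sum_it_i\Big)\dot E+\sum_is_i\,\dot\phi(X_i).\tag{7.2}$$
Thus $S$ is locally a function of $(E,\phi)$ only. So is the functional $\dot\phi\mapsto\sum s_i\dot\phi(X_i)$. Polynomials of degree $2l$ separate measures with at most $l$ atoms. Hence the measure $\sum s_i\delta_{X_i}$ depends only on $(E,\phi)$.

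Suppose that this measure is nonzero for some $(E,\phi)$. Then all polygons of the family with these $E$ and $\phi$ have a vertex at one fixed point. This is impossible, because each $(X_i,k_i)$ is a system of local coordinates and $d\ge2$.

So the measure vanishes identically, and $S\equiv0$ by (7.1). But $\partial_ES=\sum t_i>0$ by (7.2). This contradiction proves the assertion.

Polynomials are dense in $\mathfrak X$. So for a residual set of $\phi$, all the sets $\mathcal P_l(\phi)$ are null. By the coarea formula, Condition 1.3 then holds for almost every $E$.

Next, let $0\ne q\in\mathbb Z^d$. The surface measure of $\{X\in\partial\mathcal O_\phi:\nabla\phi(X)\parallel q\}$ is upper semicontinuous in $\phi$. It vanishes for polynomial $\phi$, because a compact analytic hypersurface cannot have a constant normal direction. Hence Condition 1.1 also holds on a residual set. Theorem 1.4 now gives statement $1^\circ$.

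**7.2. Polyhedra.** Let $n=1$. Near $k=0$ the function $E_1$ is simple and analytic. Its Hessian at $k=0$ is positive definite, being twice the form of the effective operator [BSu]. Moreover, $E_1(k)\ge c|k|^2$ on $[-\pi,\pi]^d$, and $E_2\ge c>0$. So for $0<E<E_0$ the Fermi surface lies in the region where the Hessian $E_1''$ is positive definite.

Suppose that Condition 1.3 fails at such an $E$. As in Subsection 7.1, we obtain an analytic family of closed polygons with this energy and with free initial data $(X_1,k_1)$. The normals $\nu_i$ at the vertices are now constant.

Take a variation with $\dot k_1\ne0$. We have $\dot X_i\cdot\nu_i=0$, $\dot k_i-\dot k_{i-1}\parallel\nu_i$, and $\dot k_i\cdot v(k_i)=0$. Therefore
$$0=\sum_i\dot X_i\cdot(\dot k_{i-1}-\dot k_i)=\sum_i\dot k_i\cdot(\dot X_{i+1}-\dot X_i)=\sum_it_i\,E_1''(k_i)\dot k_i\cdot\dot k_i>0 .$$
This contradiction shows that Condition 1.3 holds for all $E\in(0,E_0)$. Theorem 1.4 gives statement $2^\circ$. $\bullet$
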